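\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
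\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Multiplicity of vacuum black holes]{Multiplicity of vacuum black holes near collapsing Myers--Perry horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 83C57, 58J55; Secondary: 53C25, 58E07, 83E15}

\begin{document}
\begin{abstract}
Let $g_a$ be the Myers--Perry black hole of dimension $D\geq6$ with horizon radius $1$ and a single rotation parameter $a$. As $a\to\infty$, its horizon collapses to a disk on the scale of its diameter. We prove that, at infinitely many values of $a$ accumulating at $\infty$, a branch of stationary, asymptotically flat vacuum black holes issues from $g_a$. These black holes have a regular spherical horizon and are not isometric to any Myers--Perry solution. This establishes, in every dimension $D\geq6$, the existence of the \emph{bumpy black holes} predicted by Emparan and Myers.
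\end{abstract}

\maketitle

\section{Introduction}

A basic problem in General Relativity is to determine the stationary, asymptotically flat black holes allowed by the vacuum equation $\Ric=0$. In spacetime dimension $4$, the expected answer is the Kerr family. Its analogue in dimension $D\geq5$ was found by Myers and Perry~\cite{MP}, and there are no other solutions near its static member~\cite{IK,Kod}. For $D=5$, the black ring of Emparan and Reall~\cite{ER} shows that mass and angular momenta do not determine a black hole, but its horizon is not a sphere. For $D\geq 6$, Emparan and Myers~\cite{EM} predicted in 2003 a stronger failure of uniqueness: as a Myers--Perry black hole spins faster in a single plane, an infinite sequence of new solutions, with \emph{the same horizon topology and the same symmetries}, should branch off from it. In this paper we prove that prediction.

Throughout, $D\geq6$, and we set
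\[
d=D-1,\qquad n=D-4,\qquad p=D-5.
\]
Let $\Sigma=[1,\infty[\,\times S^{D-2}$, with radial coordinate $r$. The group $\mathrm O(2)\times\mathrm O(D-3)$ acts on $S^{D-2}\subset\R^2\times\R^{D-3}$, and $\varphi$ is the angle in $\R^2$. By a \emph{black hole} we mean a Ricci-flat Lorentzian metric
\begin{equation}\label{eq:form}
g=-N^2\dd t^2+X(\dd\varphi-\omega\,\dd t)^2+q
\end{equation}
on $\R\times\{r>1\}$ with the following properties:
\begin{itemize}
\item[(i)] The functions $N>0$ and $\omega$, and the Riemannian metric $h=q+X\dd\varphi^2$, are smooth, independent of $t$, and $\mathrm O(2)\times\mathrm O(D-3)$-invariant.
\item[(ii)] In Cartesian coordinates at infinity, $g$ differs from the Minkowski metric by $O(r^{-\delta})$, with two derivatives, for some $\delta>(D-3)/2$.
\item[(iii)] At $r=1$, the metric extends analytically across a bifurcate Killing horizon generated by $\partial_t+\Omega\,\partial_\varphi$, with surface gravity $\kappa>0$.
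\end{itemize}
The singly spinning Myers--Perry metrics $g_a$, $a\in\R$, with horizon radius $1$, are black holes in this sense, see \eqref{eq:MP}.

\begin{mainthm}\label{thm:main}
For every $D\geq6$, there is a sequence $a_j\to\infty$ with the following property. For each $j$, there is a real-analytic arc $(a(s),g(s))$, $s\in[0,\varepsilon[$, starting at $(a_j,g_{a_j})$, such that for $s>0$ the metric $g(s)$ is a black hole with the same $\kappa$ and $\Omega$ as $g_{a(s)}$, and is not isometric to any Myers--Perry solution.
\end{mainthm}

There is extensive non-rigorous evidence for these solutions. The argument in \cite{EM} compares $g_a$, for large $a$, with a black membrane, which has the instability of Gregory and Laflamme~\cite{GL}. The first zero modes were found numerically by Dias, Figueras, Monteiro, Santos and Emparan~\cite{DFMSE}. The first branches were constructed numerically in low dimensions by Dias, Santos and Way~\cite{DSW} and by Emparan, Figueras and Mart\'\i nez~\cite{EFM}, and there are formal expansions in $1/D$, see \cite{ST}. On the rigorous side, Hollands and Wald~\cite{HW} and Collingbourne~\cite{Col} proved linear instability results for black branes and strings. Delay~\cite{Del} recently used bifurcation to construct symmetry-breaking Poincar\'e--Einstein metrics. To our knowledge, no asymptotically flat stationary vacuum black hole other than the Myers--Perry solutions was rigorously known to exist in any dimension $D\geq6$.

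Our method is the one that Bettiol and Piccione~\cite{BP} devised for the Yamabe problem on a collapsing Riemannian submersion. When fibers of positive scalar curvature shrink, more and more functions lifted from the base become unstable directions, and this forces infinitely many bifurcations. Only this accessible part of the spectrum is examined. The main point is to show that the rest of the spectrum cannot \emph{compensate} for it. Here, the horizon of $g_a$ is fibered by round $n$-spheres of radius at most $1$ over a disk of radius about $a$. Each fiber is unstable under a change of its mass. Modulating this change by functions on the disk gives arbitrarily many unstable directions as $a\to\infty$.

Compensation is a more serious issue than in \cite{BP}, because the Hessian of the Hilbert--Einstein action has infinite index and coindex. Thus only a relative index is defined, and unstable test tensors alone do not bound it. We handle this with an explicit infinite-dimensional subspace on which the Hessian is semidefinite for every $a$. It is obtained by changing $N$ and $\omega$ arbitrarily and by \emph{displacing the horizon} inside the slice $t=0$. The sign comes from the stability of the horizon as a minimal hypersurface. No zero mode needs to be computed, nor shown to be simple.

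Theorem~\ref{thm:main} yields the following multiplicity statement, where $\mathsf M$ and $\mathsf J$ denote mass and angular momentum.

\begin{mainthm}\label{thm:mult}
Let $D\geq6$. There are pairs $(\kappa,\Omega)$, with $\Omega/\kappa>0$ arbitrarily small, that are realized by at least $3$ non-isometric black holes. There are pairs $(\mathsf M,\mathsf J)$, with $\mathsf J^{D-3}/\mathsf M^{D-2}$ arbitrarily large, that are realized by at least $2$ non-isometric black holes. All of them have horizon $S^{D-2}$, and their other angular momenta vanish.
\end{mainthm}

Section~\ref{sec:setup} sets up the variational problem and the bifurcation criterion. In Section~\ref{sec:index}, the relative index is bounded below in terms of solutions of the linearized constraint. The collapse is studied in Section~\ref{sec:collapse}, which contains the core of Theorem~\ref{thm:main} (Theorem~\ref{thm:bif}). In Section~\ref{sec:final}, we show that the bifurcating solutions are new and deduce both theorems.

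\section{Variational setup and a bifurcation criterion}\label{sec:setup}

\subsection{The Myers--Perry family}
Write points of $S^{D-2}$ as $(\sin\theta\,e^{i\varphi},\cos\theta\,\vartheta)$, with $\theta\in[0,\frac\pi2]$ and $\vartheta\in S^n$. Set $\mu=1+a^2$ and
\[
\Xi=r^2+a^2\cos^2\theta,\qquad \Theta=r^2+a^2-\mu r^{-p},\qquad \Gamma=(r^2+a^2)^2-\Theta a^2\sin^2\theta.
\]
The metric $g_a$ is \eqref{eq:form} with
\begin{equation}\label{eq:MP}
N^2=\frac{\Theta\,\Xi}{\Gamma},\quad X=\frac{\Gamma\sin^2\theta}{\Xi},\quad \omega=\frac{a\mu}{r^p\,\Gamma},\quad
q=\Xi\Big(\frac{\dd r^2}{\Theta}+\dd\theta^2\Big)+r^2\cos^2\theta\,g_{S^n}.
\end{equation}
It has $N\leq1$, and
\begin{equation}\label{eq:kappa}
\kappa=\tfrac p2+\tfrac1\mu,\qquad \Omega=\tfrac a\mu,\qquad \Area(\partial\Sigma)=\mu\,|S^{D-2}|.
\end{equation}
In the coordinate $s$ given by $r=\sqrt{1+s^2}$, the data extend analytically to the double $\R\times S^{D-2}$ of $\Sigma$. There, $h$ and $\omega$ are even and $N$ is odd.

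Regard $(s,\kappa\tau)$ as polar coordinates on $\R^2$. Then
\[
\bar g=N^2\dd\tau^2+h\qquad\text{and}\qquad A=(\omega-\Omega)\,\dd\tau
\]
are an analytic Riemannian metric and an analytic $1$-form on $M=\R^2\times S^{D-2}$. In these coordinates they also depend analytically on $a$. We normalize the measure of $M$ so that it equals $N\vol_h$ on functions independent of $\tau$, and we write $\Delta=\dv\nabla$.

With $Y=X|\dd\omega|^2/(2N^2)$, every metric \eqref{eq:form} satisfies
\begin{equation}\label{eq:scal}
\scal(g)=\scal(\bar g)+Y=\scal(h)-2N^{-1}\Delta_hN+Y.
\end{equation}
The vacuum equations for $g_a$ include
\begin{equation}\label{eq:vac}
\begin{gathered}
\scal(h)=Y,\qquad \Delta_hN=YN,\qquad \dv_h(X\nabla\omega/N)=0,\\
\Ric_{\bar g}(V,V)=-X\,\dd\omega(V)^2/(2N^2)\leq0\quad\text{for }V\perp\partial_\tau,\partial_\varphi .
\end{gathered}
\end{equation}

\subsection{The action}
Tensors on $M$ are always assumed to be invariant under the group generated by the rotations in $\tau$ and $\varphi$, by $\mathrm O(D-3)$, and by $(\tau,\varphi)\mapsto(-\tau,-\varphi)$. Invariant vector fields are tangent to the directions of $r$ and $\theta$. An invariant symmetric $2$-tensor is a sum $U=u+\sigma$ of a \emph{static} and a \emph{mixed} part,
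\[
u=u_0N^2\dd\tau^2+u_1X\dd\varphi^2+u_q,\qquad \sigma=2X\dot\omega\,\dd\tau\,\dd\varphi .
\]
To a small such $U$, we associate a metric of the form \eqref{eq:form}:
\[
g_a[U]=-(1+u_0)N^2\dd t^2-2X\dot\omega\,\dd t\,(\dd\varphi-\omega\dd t)+(1+u_1)X(\dd\varphi-\omega\dd t)^2+q+u_q .
\]

As in \cite{AKW,BMY}, the equations for $g_a[U]$ can be read on $M$. Indeed, $g_a[U]$ arises from the complex tensor $\bar g+u+i\sigma$ in two steps. First replace $\dd\varphi$ with $\dd\varphi+iA$, and then replace $(\tau,\varphi)$ with $(it,\varphi-\Omega t)$. The second step commutes with taking curvature. The first adds $i\,\dd A$ to one structure equation and does not affect derivatives of invariant functions. Hence, in the new coframe, the Ricci tensor of $g_a[U]$ is that of $\bar g+u+i\sigma$ plus terms of order at most one in $U$. The coefficients of these terms are built from the analytic tensors $\dd A=O(r^{-D})$ and $\partial_\varphi=O(r)$, and from their first derivatives, and each term contains $\dd A$ or $\nabla\dd A$. In particular, nothing is singular at the horizon or on the axes.

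Let $\cA$ be the Hilbert--Einstein action of $g_a[U]$ per unit time, that is, the integral of \eqref{eq:scal} over $M$. Only its variations are used. Let $Q_a$ be its Hessian at $U=0$, and set
\[
BU=\dv_{\bar g}u-\tfrac12\,\dd\tr_{\bar g}u,\qquad \widetilde Q_a(U)=Q_a(U)-\|BU\|_{L^2}^2 .
\]
Mixed tensors are trace-free and divergence-free, so the usual second variation formula gives
\begin{equation}\label{eq:Q}
\widetilde Q_a(U)=\int_M\Big(-\tfrac12|\nabla u|^2+\tfrac14|\dd\tr u|^2+\tfrac12|\nabla\sigma|^2\Big)+\text{lower order terms}.
\end{equation}
The lower order terms have coefficients $O(r^{-d})$. Let $\cH$ be the completion of the compactly supported invariant tensors in the norm $\|\nabla U\|_{L^2}$, and let $\cM\subset\cH$ be the subspace of mixed ones. By the Hardy inequality and the Rellich theorem, the lower order terms define a compact form on $\cH$. Moreover, by \eqref{eq:scal},
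\begin{equation}\label{eq:mixed}
Q_a(\sigma)=\int_\Sigma XN^{-1}|\dd\dot\omega|^2\,\vol_h .
\end{equation}
This is positive for $\sigma\neq0$. In view of \eqref{eq:Q}, it is coercive on $\cM$.

For tensors independent of $\tau$, analysis on the end of $M$ is that of an asymptotically flat $d$-manifold. Let $C^{k,\alpha}_\epsilon$ be the H\"older space of invariant tensors that are $O(r^{-\epsilon})$. Then $\nabla^*\nabla\colon C^{2,\alpha}_\epsilon\to C^{0,\alpha}_{\epsilon+2}$ is an isomorphism for $0<\epsilon<d-2$, and likewise in weighted Sobolev spaces, see \cite{Bar,LP}. Fix $\delta\in\,]\frac d2-1,d-2[$ and put $\cX=C^{2,\alpha}_\delta$. Let
\[
\cG_a(U)\in C^{0,\alpha}_{\delta+2}
\]
be the $L^2$-gradient of $\cA-\frac12\|BU\|^2_{L^2}$. It is real-analytic in $(a,U)$ near $\R\times\{0\}$, and $\cG_a(0)=0$. Since $2\delta+2>d$, it is the gradient of the analytic function $\int_0^1\langle\cG_a(sU),U\rangle_{L^2}\,\dd s$ on $\cX$.

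By \eqref{eq:Q}, the derivative $\cG_a'(0)$ is elliptic and Fredholm of index $0$. Its kernel $K_a$ coincides with the kernel of $\widetilde Q_a$ on $\cH$. Elements of $K_a$ are analytic and are $O(r^{2-d})$, with the corresponding decay of derivatives. We call $a$ a \emph{degeneracy value} if $K_a\neq0$. We call $a_*$ a \emph{bifurcation value} if $(a_*,0)$ is a limit of zeros $(a,U)$ of $\cG$ with $U\neq0$.

\subsection{The gauge}
For an invariant vector field $V$, let $U_V$ be the variation of $U$ that produces the variation $\Lie_Vg_a[U]$. At $U=0$, its static part is $\Lie_V\bar g$, and $Q_a(U_V,\cdot)=0$. The operator
\begin{equation}\label{eq:FP}
V\longmapsto B(\Lie_V\bar g)=-\nabla^*\nabla V+\Ric_{\bar g}(V)
\end{equation}
is injective on decaying invariant fields, by \eqref{eq:vac}. Hence it is an isomorphism $C^{2,\alpha}_{\delta-1}\to C^{0,\alpha}_{\delta+1}$. Since $d\geq5$, it is also an isomorphism from $\{V:r^{-2}V,\,r^{-1}\nabla V,\,\nabla^2V\in L^2\}$ onto $L^2$.

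\begin{lemma}\label{lem:gauge}
The following hold.
\begin{itemize}
\item[(a)] If $\cG_a(U)=0$ and $U$ is small, locally uniformly in $a$, then $g_a[U]$ is a black hole with the same $\kappa$ and $\Omega$ as $g_a$.
\item[(b)] If $U\in K_a$, then $BU=0$. If, in addition, $u=\Lie_V\bar g$ on some open set, for some local vector field $V$, then $U=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The equation is an analytic elliptic system, so $U$ is analytic. By the Bianchi identity, the gradient of $\cA$ is orthogonal to every $U_V$ with $V\in C^{2,\alpha}_{\delta-1}$. Thus $\langle BU,BU_V\rangle_{L^2}=0$. The map $V\mapsto BU_V$ is a small perturbation of \eqref{eq:FP}, so we can choose $V$ with $BU_V=BU$. It follows that $BU=0$, and hence that $g_a[U]$ is Ricci-flat. It is asymptotically flat because $U\in\cX$.

The complex form of $g_a[U]$ is analytic on $M$ and invariant under rotations of $\R^2$. Let $(x,y)$ be Cartesian coordinates on $\R^2$. The substitution $y=iT$ turns these rotations into boosts, and extends $g_a[U]$ analytically across $x=|T|$. The boost field is $\kappa^{-1}(\partial_t+\Omega\,\partial_\varphi)$, which gives (iii).

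(b) The argument above, linearized at $0$, gives $BU=0$. The equation $\Lie_V\bar g=u$ prolongs to a closed system $\nabla^2V=\mathrm{Rm}*V+\nabla u$ with analytic coefficients, where we suppress contractions. Since $M$ is simply connected, the local solution continues to a global one. By averaging, we may take it to be invariant.

Integrating the system along rays shows that $V$ is a Euclidean Killing field plus $O(r^{1-\delta})$. No nonzero Killing field of $\R^d$ is invariant under $\mathrm O(2)\times\mathrm O(D-3)$. So $V\in C^{2,\alpha}_{\delta-1}$, and $V=0$ by \eqref{eq:FP}. Thus $u=0$, and then $\sigma=0$ by \eqref{eq:mixed}.
\end{proof}

\subsection{Degeneracy values}
The nondegeneracy of $g_0$ is essentially due to Ishibashi and Kodama~\cite{IK,Kod}. We give a direct proof, which linearizes the conformal splitting argument of Agostiniani and Mazzieri~\cite{AM}.

\begin{lemma}\label{lem:discrete}
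We have $K_0=0$. Hence, the degeneracy values have no accumulation point in $\R$.
\end{lemma}

\begin{proof}
Let $U\in K_0$. Since $BU=0$ and $\omega=0$, the static part $u$ solves the linearized static vacuum equations. For a static vacuum solution, set $\hat h=(1-N^2)^{2/(d-2)}h$ and $b=\log\frac{1+N}{1-N}$. With respect to $\hat h$, these satisfy (see \cite{AM})
\begin{equation}\label{eq:AM}
\Delta b=0,\qquad \Ric-\coth b\;\nabla^2b=\tfrac1{d-2}\big(|\nabla b|^2\hat h-\dd b\otimes\dd b\big).
\end{equation}
The Bochner formula then gives
\[
\Delta|\nabla b|^2-\coth b\,\big\langle\nabla|\nabla b|^2,\nabla b\big\rangle=2|\nabla^2b|^2 .
\]
For $g_0$, we have $\hat h=\dd x^2+g_{S^{d-1}}$, $x\geq0$, and $b=(d-2)x$. Since $u=O(r^{2-d})$, the variations of $\hat h$ and $b$ are bounded, together with their derivatives.

The variation $w$ of $|\nabla b|^2$ solves $\Delta w-\coth b\,\langle\nabla w,\nabla b\rangle=0$. It vanishes at $x=0$, where $|\nabla b|=2\kappa$ is fixed. The function $\cosh b$ solves the same equation and tends to infinity. By the maximum principle, $|w|\leq\epsilon\cosh b$ for all $\epsilon>0$, so $w=0$.

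After adding a Lie derivative, we may therefore assume that $b$ does not vary, and that the variation of $\hat h$ is a family $\zeta(x)$ of tensors on $S^{d-1}$. The tensor $T=\zeta'$ is a multiple of the variation of $\nabla^2b$, which is gauge invariant. So $T$ is bounded, and $T(0)=0$ by parity. The first equation in \eqref{eq:AM} and the mixed components of the second give $\tr T=0$ and $\dv T=0$. The tangential components give
\begin{equation}\label{eq:zeta}
2\,\Ric'_{S^{d-1}}(\zeta)-2(d-2)\zeta=T'+(d-2)\coth b\;T .
\end{equation}
Differentiating in $x$, we get
\[
(\nabla^*\nabla+2)T=T''+(d-2)\coth b\;T'-(d-2)^2(\sinh b)^{-2}\,T .
\]
Thus $y=\int_{S^{d-1}}|T|^2$ satisfies $(y'\sinh b)'\geq4y\sinh b$ and $y(0)=0$. Being bounded, $y$ vanishes identically.

By \eqref{eq:zeta}, $\zeta$ is an infinitesimal Einstein deformation of the round sphere, independent of $x$. It is therefore a Lie derivative \cite[Ch.~12]{Bes}. Hence $u$ is a Lie derivative on $\{r>1\}$, and $U=0$ by Lemma~\ref{lem:gauge}(b). The last claim follows from the analytic Fredholm theorem.
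\end{proof}

\subsection{The relative index}
Set $\Pi U=(\tr u,\sigma)$. Since $\frac14>\frac1{2D}$, the leading part of \eqref{eq:Q} is positive definite on pure trace and mixed tensors. It is negative definite on their complement $\ker\Pi$.

Suppose $a$ is not a degeneracy value, and let $\cH=\cH_+\oplus\cH_-$ be the spectral splitting of $\widetilde Q_a$. Its projections differ by compact operators from those of the leading part. Hence $\Pi|_{\cH_-}$ is compact, and $\Pi\colon\cH_+\to\Pi\cH$ is Fredholm. Define
\[
i(a)=\ind\big(\Pi|_{\cH_+}\big)\in\mathbb Z .
\]
This is a relative Morse index, as in \cite{Abb,FPR}, and it is locally constant in $a$. It can be computed with any maximal uniformly positive subspace in place of $\cH_+$, because such a subspace is the graph of a bounded map $\cH_+\to\cH_-$.

\begin{proposition}\label{prop:criterion}
If $i(a)$ has different values on the two sides of a degeneracy value $a_*$, then $a_*$ is a bifurcation value. Moreover, there is an analytic arc of zeros $(a(s),U(s))$ of $\cG$, starting at $(a_*,0)$, with $U(s)\neq0$ for $s>0$.
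\end{proposition}

\begin{proof}
Let $K=K_{a_*}$. Choose a space $\cW$ of smooth, compactly supported tensors for which the $L^2$-pairing $\cW\times K\to\R$ is perfect. Let $\cX'\subset\cX$ and $\cH'\subset\cH$ be the annihilators of $\cW$. For $(a,v)\in\R\times K$ near $(a_*,0)$, the Implicit Function Theorem gives a unique small $U'(a,v)\in\cX'$ with $\cG_a(v+U')\in\cW$. It is analytic, and
\begin{equation}\label{eq:LS}
\|U'(a,v)\|_{\cX}\leq C\,\|v\|\,\big(\|v\|+|a-a_*|\big).
\end{equation}
Let $\Phi_a(v)$ be the potential of $\cG_a$, evaluated at $v+U'(a,v)$. The critical points of $\Phi_a$ correspond exactly to the small zeros of $\cG_a$.

For $a$ near $a_*$, the form $\widetilde Q_a$ is nondegenerate on $\cH'$. Its restriction to the $\widetilde Q_a$-orthogonal complement of $\cH'$ is the Hessian of $\Phi_a$ at $0$. So, for $a\neq a_*$, the number $i(a)$ is the coindex of this Hessian plus the index of $\Pi$ on the positive space of $\widetilde Q_a|_{\cH'}$. The second summand is constant near $a_*$. Therefore, the Morse index of $\Phi_a$ at $0$ changes at $a_*$.

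An isolated degeneracy of a family of smooth functions at which the Morse index changes is a bifurcation point \cite[Thm II.7.3]{Kie}. The arc is given by the Curve Selection Lemma, applied to the semianalytic set $\{v\neq0,\ \dd\Phi_a(v)=0\}$.
\end{proof}

We estimate $i(a)$ with the next lemma, in which $L^2$ may be any Hilbert space.

\begin{lemma}\label{lem:abstract}
Suppose $a$ is not a degeneracy value. Let $\cU\subset\cH\oplus L^2$ be a linear subspace on which $\widetilde Q_a(U)-\|Z\|^2\geq0$. Let $\Pi'$ be a compact perturbation of $(U,Z)\mapsto J\,\Pi U$, where $J$ is an isomorphism. If $\Pi'(\cU)$ is dense, then $i(a)\geq\dim(\cU\cap\ker\Pi')$.
\end{lemma}

\begin{proof}
On the closure $\overline\cU$, the components in $\cH_-$ and $L^2$ are bounded by the component in $\cH_+$. Thus the projection $\pi_+\colon\overline\cU\to\cH_+$ is injective with closed range, and $\ind\pi_+\leq0$. On $\overline\cU$, the operator $\Pi'$ is a compact perturbation of $J\,\Pi\,\pi_+$. It is therefore semi-Fredholm, with index $i(a)+\ind\pi_+\leq i(a)$. Its range is closed and dense, so its index is the dimension of its kernel.
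\end{proof}

\section{Index estimates from the constraint equation}\label{sec:index}

In this section $a$ is fixed, and $\rho$ denotes the distance to $\partial\Sigma$ in $(\Sigma,h)$.

\subsection{The Hamiltonian form of the action}
For a vector density $P$ on $\Sigma$, define
\[
Y(h,P)=\frac{|P/\vol_h|^2}{2X},\qquad \cC(h,P)=\big(\scal(h)-Y(h,P)\big)\vol_h .
\]
The background value is $P=XN^{-1}\nabla\omega\,\vol_h$. By \eqref{eq:vac}, it is divergence-free and satisfies $\cC(h,P)=0$, on the whole double of $\Sigma$. With $\kappa$ a fixed constant, consider
\[
\cF(h,N,P)=\int_\Sigma N\,\cC(h,P)+2\kappa\,\Area_h(\partial\Sigma),\qquad \cI=\cF+\int_\Sigma P\cdot\dd\omega .
\]
We use compactly supported invariant variations $(k,\dot N,\dot\omega,\dot P)$ that are smooth up to $\partial\Sigma$, with $\dot N=O(\rho)$, $\dot\omega=O(\rho^2)$, and $\dot P/X$ smooth.

The background is a critical point of $\cI$. The interior equations are the vacuum equations. The boundary term of $\int N\,\cC$ is $-\kappa\int_{\partial\Sigma}\tr_{\partial\Sigma}k$, which cancels the variation of the area term.

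Call a variation \emph{regular} if
\begin{equation}\label{eq:regular}
k(\partial_\rho,\cdot)=2(\dot N/N)\,\dd\rho\qquad\text{along }\partial\Sigma .
\end{equation}
In that case, $U=k+2N\dot N\dd\tau^2+2X\dot\omega\,\dd\tau\,\dd\varphi$ is a Lipschitz tensor on $M$, so $U\in\cH$. The data of $g_a[sU]$ satisfy $|\nabla N|=\kappa$ on $\partial\Sigma$. Integrating the term $\Delta_hN$ in \eqref{eq:scal} and completing the square in $P$, we get, up to a constant,
\[
\cI=\cA-\frac12\int_\Sigma \frac NX\,\Big|\frac P{\vol_h}-\frac{X\nabla\omega}N\Big|^2\vol_h .
\]
Since $\partial\Sigma$ has codimension $2$ in $M$, it contributes no boundary term for Lipschitz metrics, and the second variation of $\cA$ is still $Q_a(U)$. Hence, for regular variations,
\begin{equation}\label{eq:IQ}
\cI''=Q_a(U)-\|Z\|^2_{L^2(M)},
\end{equation}
where $X^{1/2}Z$ is the variation of $P/\vol_h-X\nabla\omega/N$.

Denote by $\cC'$ and $\cF''$ the derivatives of $\cC$ and $\cF$ with respect to $h$ alone. After an integration by parts, $\cF''$ is continuous for the norm
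\begin{equation}\label{eq:norm}
\|k\|^2=\int_\Sigma\big(|\nabla k|^2+r^{-2}|k|^2\big)\vol_h+\int_{\partial\Sigma}|k|^2 .
\end{equation}
We extend it by continuity.

\subsection{Displacing the horizon}
\begin{lemma}\label{lem:stable}
The horizon $\partial\Sigma$ is a stable minimal hypersurface in the double of $(\Sigma,h)$.
\end{lemma}

\begin{proof}
The level sets of $r$ have area element $\sqrt\Gamma\,r^n\sin\theta\cos^n\theta$. Their mean curvature is therefore $\sqrt{\Theta/\Xi}\;\partial_r\log(\sqrt\Gamma\,r^n)$. At $r=1$, we have $\Gamma=\mu^2$ and $\partial_r\Gamma=4\mu-(2+p\mu)a^2\sin^2\theta$, so
\[
\partial_r\log(\sqrt\Gamma\,r^n)\geq n+\tfrac1\mu-\tfrac p2>0 .
\]
Thus the mean curvature has positive $s$-derivative at $s=0$. This gives a positive supersolution of the Jacobi operator.
\end{proof}

\begin{proposition}\label{prop:index}
Suppose $a$ is not a degeneracy value. Let $\cE$ be a finite-dimensional space of invariant symmetric tensors on $\Sigma$ that extend to smooth even tensors on the double, and that are $O(r^{2-d})$, with the corresponding decay of derivatives. Assume
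\[
\cC'(e)=0\qquad\text{and}\qquad \cF''(e,e)>0\qquad\text{for all }e\in\cE\setminus\{0\}.
\]
Then $i(a)\geq\dim\cE$.
\end{proposition}

\begin{proof}
Let $e\in\cE$. Let $\lambda=O(r^{-\delta})$ be an invariant function, smooth up to $\partial\Sigma$, with $\partial_\rho\lambda=0$ there. Let $\dot\omega$ correspond to an arbitrary element of $\cM$. Fix a cutoff function $\chi(\rho)$, equal to $1$ near $\rho=0$ and supported in a Fermi collar. Set
\[
f=\kappa^{-1}\lambda|_{\partial\Sigma},\qquad \xi=\chi\,\big(f\,\partial_\rho-\rho\,\nabla^{\partial\Sigma}f\big),\qquad \nu=\tfrac12\chi\,e(\partial_\rho,\partial_\rho),
\]
and consider the variation
\begin{equation}\label{eq:variation}
k=e+\Lie_\xi h,\qquad \dot N=\nu N+\xi(N)-\lambda,\qquad \dot\omega,\qquad \dot P=\Lie_\xi P .
\end{equation}
Along $\partial\Sigma$, we have $(\Lie_\xi h)(\partial_\rho,\cdot)=0$. Also, $\xi(N)-\lambda=O(\rho^2)$, because $N$ is odd and $\partial_\rho\lambda=0$. So \eqref{eq:regular} holds, and \eqref{eq:variation} defines a pair $(U,Z)\in\cH\oplus L^2$ that depends linearly on $(e,\lambda,\dot\omega)$.

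\emph{Step 1: We claim that}
\begin{equation}\label{eq:semidef}
Q_a(U)-\|Z\|^2\geq\cF''(e,e).
\end{equation}
By continuity, we may assume that $\lambda$ and $\dot\omega$ are smooth and compactly supported. We may also cut off $e$ far outside the supports of $\dot N$ and $\xi$, so that $\cC'(e)=0$ on these supports. Let $\Phi_s$ be the flow of $\xi$, extended smoothly to the double. The curve
\[
h_s=\Phi_s^*(h+se),\qquad N_s=N+s\dot N,\qquad \omega_s=\omega+s\dot\omega,\qquad P_s=\Phi_s^*P
\]
is tangent to \eqref{eq:variation}. Each $P_s$ is divergence-free with the same flux, and $\omega_s=\Omega$ on $\partial\Sigma$. Hence $\int P_s\cdot\dd\omega_s$ is constant. Up to a constant, $\cI$ equals
\[
\int_\Sigma N_s\,\Phi_s^*\,\cC(h+se,P)+2\kappa\,\Area_{h+se}\big(\Phi_s(\partial\Sigma)\big)
\]
along this curve. We differentiate twice at $s=0$. In the first term, the contributions of $\dot N$ and $\xi$ vanish, because $\cC(h,P)=0$ and $\cC'(e)=0$ on their supports. In the second, the term bilinear in $e$ and $\xi$ vanishes, because $\partial\Sigma$ is totally geodesic for every even metric $h+se$. What remains is $\cF''(e,e)$ plus $2\kappa$ times the second variation of area in the direction $f$. The claim follows from Lemma~\ref{lem:stable} and \eqref{eq:IQ}.

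\emph{Step 2: A gauge invariant substitute for $\Pi$.} Let $\scal'(U)$ be the linearization of $\scal(g_a[U])$. It lies in the dual of the space of invariant functions of finite Dirichlet energy on $M$. Define
\[
\Pi'(U,Z)=\Big(\scal'(U)+X^{1/2}N^{-1}\langle\nabla\om,Z\rangle-\dv BU,\ \ Q_a(U,\cdot)|_{\cM}\Big),
\]
where $\om=\omega$ is the background function. Modulo compact operators, the first component is $-\frac12\Delta\tr u$. The second is $Q_a(\sigma,\cdot)|_\cM$, which is an isomorphic image of $\sigma$. So $\Pi'$ has the form required in Lemma~\ref{lem:abstract}.

By \eqref{eq:FP}, for each $U$ there is a unique $V$ such that $\hat U=U+U_V$ satisfies $B\hat U=0$. This correction changes neither $Q_a(U,\cdot)$ nor $\scal'(U)$. Let $\cU$ be the space of pairs $(\hat U,Z)$ obtained from \eqref{eq:variation}. By \eqref{eq:semidef},
\begin{equation}\label{eq:semidef2}
\widetilde Q_a(\hat U)-\|Z\|^2\geq\cF''(e,e)\geq0\qquad\text{on }\cU .
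\end{equation}

\emph{Step 3: The range and kernel of $\Pi'$ on $\cU$.} By \eqref{eq:scal} and the definition of $Z$, the first component of $\Pi'(\hat U,Z)$ is the variation of
\[
\scal(h)-2N^{-1}\Delta_hN+Y(h,P)
\]
along \eqref{eq:variation}. This expression does not involve $\omega$. It vanishes identically on the background, so its variation along $\Lie_\xi(h,N,P)$ is zero. Hence the first component equals
\[
N^{-1}\big(2(\Delta_h-Y)\lambda+\gamma_e\big),
\]
where $\gamma_e$ depends linearly on $e$, is smooth up to $\partial\Sigma$, and is $O(r^{-d})$.

Since $Y\geq0$, the Neumann problem for $\Delta_h-Y$ is uniquely solvable among functions that are $O(r^{-\delta})$. So, for any $e$, we can choose $\lambda$ to make the first component any prescribed smooth, compactly supported, invariant function. By the coercivity of \eqref{eq:mixed}, we can then choose $\dot\omega$ to prescribe the second component arbitrarily.

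Thus $\Pi'(\cU)$ is dense. Prescribing zero for both components defines a linear map $\cE\to\cU\cap\ker\Pi'$, which is injective by \eqref{eq:semidef2}. The result follows from Lemma~\ref{lem:abstract}.
\end{proof}

\section{Bifurcation on collapsing horizons}\label{sec:collapse}

\subsection{The limit geometry}
On $\{\theta<\frac\pi2\}$, use the coordinates $(s,\vartheta,x)$, where $x=a\sin\theta\,e^{i\varphi}\in\R^2$. By \eqref{eq:MP} and \eqref{eq:kappa}, as $a\to\infty$ we have
\begin{equation}\label{eq:limit}
h\to h_F+|\dd x|^2,\qquad N^2\to1-r^{-p},\qquad Y\to0,\qquad \kappa\to\tfrac p2 ,
\end{equation}
smoothly on compact subsets of the double. Here,
\[
h_F=\frac{\dd r^2}{1-r^{-p}}+r^2g_{S^n}
\]
is the spatial Schwarzschild metric on the \emph{fiber} $F=[1,\infty[\,\times S^n$. Note that $n=p+1$.

To correct test tensors so that they satisfy the constraint, we need an estimate that is uniform in $a$. For functions $\psi$ on $\Sigma$, let
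\[
\|\psi\|_a^2=\int_\Sigma\big(|\nabla\psi|^2+Y\psi^2\big)\vol_h .
\]

\begin{lemma}\label{lem:hardy}
There is $C=C(D)$ such that, for all $a$ and all $\psi=O(r^{2-d})$,
\[
\int_{\{\theta\leq\pi/4\}}r^{-2}\psi^2\,\vol_h+\int_{\partial\Sigma\cap\{\theta\leq\pi/4\}}\psi^2\leq C\,\|\psi\|_a^2 .
\]
\end{lemma}

\begin{proof}
For $\theta\leq\frac\pi4$, both $\Xi$ and $\sqrt\Gamma$ are comparable to $r^2+a^2$, uniformly in $a$. Also,
\[
1-r^{-p}\leq\Theta/(r^2+a^2)\leq1-r^{-p-2}.
\]
So, along each $s$-line, $|\nabla\psi|^2\geq C^{-1}\psi_s^2$. Up to a factor depending only on the angles, the volume density is comparable to $w=(r^2+a^2)(1+s)^n$. Since $(w/(1+s))'\geq(n-1)\,w/(1+s)^2$, integration by parts gives
\[
w(0)\psi(0)^2+(n-1)\int_0^\infty\frac{\psi^2\,w}{(1+s)^2}\,\dd s\leq2\int_0^\infty\frac{|\psi\,\psi_s|\,w}{1+s}\,\dd s .
\]
As $n\geq2$, the Cauchy--Schwarz inequality concludes the proof.
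\end{proof}

\subsection{Unstable directions lifted from the base}
The test tensors below come from the negative specific heat of the Schwarzschild black hole, as in \cite{HW}. For a related use of conformal corrections, see \cite{FMR}.

\begin{proposition}\label{prop:unstable}
For every $m$ and all sufficiently large $a$, there is a space $\cE$ of dimension $m$ that satisfies the hypotheses on $\cE$ in Proposition~\ref{prop:index}.
\end{proposition}

\begin{proof}
\emph{Step 1: The fiber.} For $R\geq4$, let $\chi_R(r)=\chi_1(r/R)$, where $\chi_1=1$ on $[0,1]$ and $\chi_1=0$ on $[2,\infty[$. For small $\epsilon$, consider
\[
\frac{\dd r^2}{1-(1+\epsilon\chi_R)\,r^{-p}}+r^2g_{S^n},\qquad r\geq(1+\epsilon)^{1/p}.
\]
This metric has scalar curvature $\epsilon\,n\,\chi_R'\,r^{-n}$, and it doubles smoothly across its boundary. Pull it back to $F$ by diffeomorphisms of the doubles that commute with the reflection, do not depend on $R$, and are the identity for $r\geq2$. Let $k_R$ be the $\epsilon$-derivative at $0$ of the resulting curve. It is even and compactly supported, and its norm \eqref{eq:norm} on $F$ is bounded independently of $R$.

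Let $\cF_F$ be the functional $\cF$ on $F$, with $N^2=1-r^{-p}$, $P=0$ and $\kappa=\frac p2$. Along this curve,
\[
\frac{\cF_F}{|S^n|}=n\epsilon\int_R^{2R}\chi_R'\,\Big(1-\frac{\epsilon\chi_R}{r^p-1}\Big)^{-1/2}\dd r+p\,(1+\epsilon)^{n/p}.
\]
Since $h_F$ is a critical point of $\cF_F$, we obtain
\begin{equation}\label{eq:fiber}
\cF_F''(k_R,k_R)=|S^n|\,\frac np+O(R^{-p}),\qquad \big\|r\,\scal'(k_R)\big\|^2_{L^2(F)}=O(R^{-p}).
\end{equation}

\emph{Step 2: Modulation.} Fix an $m$-dimensional space of smooth, compactly supported radial functions $\beta$ on $\R^2$. For $\beta$ in this space with $\|\beta\|_{L^2}=1$, and $L>0$, set
\[
k=L^{-1}\beta(x/L)\,k_R .
\]
For large $a$, this is an even invariant tensor on $\Sigma$, supported in $\{\theta\leq\frac\pi4\}$. Write $\cC'(k)=\gamma\,\vol_h$. In the limit geometry \eqref{eq:limit},
\[
\gamma=L^{-1}\beta(x/L)\,\scal'(k_R)-L^{-3}(\Delta\beta)(x/L)\,\tr k_R .
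\]
Moreover, in that geometry $\cF''(k,k)\to\cF_F''(k_R,k_R)$ as $L\to\infty$.

Let $\eta>0$. By \eqref{eq:fiber} and \eqref{eq:limit}, we can choose first $R$, then $L$, and then $a_0$, so that for all $a\geq a_0$ and all such $\beta$,
\begin{equation}\label{eq:small}
\cF''(k,k)\geq|S^n|,\qquad \|r\gamma\|_{L^2}\leq\eta,\qquad \|k\|\leq C .
\end{equation}
We may also assume that $r|\nabla N|+r^2|\mathrm{Rm}_h|+r^2Y\leq C$ on the support of $k$. Here and below, $C$ does not depend on $\eta$, $R$, $L$ or $a$.

\emph{Step 3: Conformal correction.} Let $c=4(d-1)/(d-2)$. For any metric $h_1$ and any positive function $\Psi$, we have
\begin{equation}\label{eq:conf}
\cC\big(\Psi^{4/(d-2)}h_1,P\big)=\Psi\big(-c\,\Delta_{h_1}\Psi+\scal(h_1)\Psi-Y(h_1,P)\Psi^{1-c}\big)\vol_{h_1}.
\end{equation}
Let $\psi=O(r^{2-d})$ solve $c\,(\Delta_h-Y)\psi=\gamma$ with Neumann condition, and put
\[
e=k+\tfrac4{d-2}\,\psi\,h .
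\]
Then $e$ is smooth and even, it depends linearly on $\beta$, and $\cC'(e)=0$ by \eqref{eq:conf}. Multiplying the equation by $\psi$ and using Lemma~\ref{lem:hardy}, we get $\|\psi\|_a\leq C\eta$.

To compute $\cF''(e,e)$, use the curve with metric $\Psi^{4/(d-2)}h_1$ and lapse $N/\Psi$, where $h_1=h+\epsilon k$ and $\Psi=1+\epsilon\psi$. The variation of the lapse does not contribute, because $\cC'(e)=0$. The computation is done for compactly supported $\psi$ and extended by continuity. By \eqref{eq:conf}, along this curve $\cF$ equals
\[
\int_\Sigma N\big(-c\,\Delta_{h_1}\Psi+\scal(h_1)\Psi-Y(h_1,P)\Psi^{1-c}\big)\vol_{h_1}+2\kappa\int_{\partial\Sigma}\Psi^{c/2}\,\dd\Area_{h_1}.
\]
Hence
\begin{equation}\label{eq:split}
\cF''(e,e)=\cF''(k,k)+\ell(k,\psi)-c(c-1)\int_\Sigma NY\psi^2\,\vol_h+\kappa c\,\big(\tfrac c2-1\big)\int_{\partial\Sigma}\psi^2,
\end{equation}
where $\ell$ is bilinear. After one integration by parts, which has no boundary term since $N=0$ on $\partial\Sigma$, we find
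\[
|\ell(k,\psi)|\leq C\int_\Sigma\big(|\nabla k|+r^{-1}|k|\big)\big(|\nabla\psi|+r^{-1}|\psi|\big)\vol_h+C\int_{\partial\Sigma}|k|\,|\psi| .
\]
By Lemma~\ref{lem:hardy} and \eqref{eq:small}, this is at most $C\eta$. The third term on the right of \eqref{eq:split} is at least $-C\eta^2$, because $N\leq1$. The last term is nonnegative, because $c>2$.

Thus $\cF''(e,e)\geq|S^n|-C\eta-C\eta^2$, which is positive for small $\eta$. In particular, $\beta\mapsto e$ is injective, and we take $\cE$ to be its image.
\end{proof}

\begin{theorem}\label{thm:bif}
For every $D\geq6$, the family $g_a$ has a sequence of bifurcation values $a_j\to\infty$. An analytic arc of nontrivial zeros of $\cG$ issues from each $(a_j,0)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:discrete}, the integer $i(a)$ is defined and locally constant outside a set with no accumulation point in $\R$. By Propositions~\ref{prop:index} and \ref{prop:unstable}, $i(a)\to\infty$ as $a\to\infty$. So $i$ jumps at arbitrarily large degeneracy values, and Proposition~\ref{prop:criterion} applies at each jump.
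\end{proof}

\subsection{Sharpness of the dimension hypothesis}
The assumption $D\geq6$ says that the horizon fibers $S^n$ have positive scalar curvature, just as the fibers in \cite{BP} do. If $D=5$, the fibers are circles, and $F$ carries no Schwarzschild metric. In that case the conclusion fails. With two axial symmetries and the axis structure of the Myers--Perry solution, a black hole is determined by its mass and angular momenta, see \cite{HY}.

\section{Multiplicity of black holes}\label{sec:final}

It remains to show that the bifurcating solutions are not Myers--Perry metrics in other coordinates. Isometries are understood to be defined up to and including the horizon.

Consider a singly spinning Myers--Perry solution with arbitrary horizon radius, and let $\alpha\geq0$ be the ratio of its rotation parameter to that radius. By \eqref{eq:kappa}, it has the scale invariant quantities
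\begin{equation}\label{eq:invariants}
\frac\Omega\kappa=\frac{2\alpha}{p\alpha^2+p+2},\qquad \kappa^{D-2}\Area=|S^{D-2}|\,(1+\alpha^2)\Big(\frac p2+\frac1{1+\alpha^2}\Big)^{D-2}.
\end{equation}
So, for large $a$, exactly two such solutions have the same $\kappa$ and $\Omega$ as $g_a$. One is $g_a$ itself. The other is a slowly rotating solution $g_a^{\mathrm{slow}}$, with $\alpha=(p+2)/(pa)$. As $a\to\infty$, the second quantity in \eqref{eq:invariants} tends to infinity for $g_a$ and stays bounded for $g_a^{\mathrm{slow}}$.

\begin{proposition}\label{prop:new}
Let $a_*$ be a sufficiently large bifurcation value. If $(a,U)$ is a zero of $\cG$ close to $(a_*,0)$ and $U\neq0$, then $g_a[U]$ is not isometric to any Myers--Perry solution.
\end{proposition}

\begin{proof}
Suppose not, and let $(a_l,U_l)\to(a_*,0)$ be a sequence of counterexamples. By \eqref{eq:LS}, a subsequence of $U_l/\|U_l\|_\cX$ converges in $\cX$ to some $U_\infty\in K_{a_*}\setminus\{0\}$.

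Up to sign, an isometry preserves the asymptotic time translation and the normalized horizon generator. Hence it preserves $\kappa$ and the field $\Omega\,\partial_\varphi$. This field vanishes on a codimension $2$ axis that reaches infinity. So the Myers--Perry solution in question is singly spinning, with the same $\kappa$ and $\Omega$ as $g_{a_l}$. The horizon area of $g_{a_l}[U_l]$ is close to that of $g_{a_*}$, which excludes $g_{a_l}^{\mathrm{slow}}$. Thus $g_{a_l}[U_l]$ is isometric to $g_{a_l}$.

The isometry maps symmetry orbits to symmetry orbits. It therefore induces a map $\Phi_l$ of the orbit space, with coordinates $(r,\theta)$, that preserves $q$, $N$, $X$, and the radius $z$ of the spheres $S^n$. For $g_{a_l}$, the functions $(X,z)$ are one-to-one coordinates on the region where both are large. On a fixed relatively compact open subset of that region, $\Phi_l$ is thus determined by the functions $(X,z)$ of the two metrics. Hence $\Phi_l-\mathrm{id}=O(\|U_l\|_\cX)$ there, in $C^{2,\alpha}$.

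Dividing by $\|U_l\|_\cX$ and passing to a subsequence, we obtain a local vector field $V$ such that the static part of $U_\infty$ equals $\Lie_V\bar g$ on an open set. By Lemma~\ref{lem:gauge}(b), $U_\infty=0$, a contradiction.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:bif}, Lemma~\ref{lem:gauge}(a) and Proposition~\ref{prop:new}, with $g(s)=g_{a(s)}[U(s)]$.

To deduce Theorem~\ref{thm:mult}, take $j$ large and $s>0$ small. The black holes $g(s)$, $g_{a(s)}$ and $g_{a(s)}^{\mathrm{slow}}$ are pairwise non-isometric and have the same $\kappa$ and $\Omega$. By \eqref{eq:invariants}, $\Omega/\kappa\to0$ as $j\to\infty$. This proves the first statement.

For the second, recall that $\mathsf J$ is a Komar integral over the horizon, and that $\mathsf M$ is determined by $\kappa$, $\Omega$, $\mathsf J$ and the area through the Smarr formula \cite{MP}. So $\mathsf M$ and $\mathsf J$ are continuous along the arc. The other angular momenta vanish, by $\mathrm O(D-3)$-invariance. For $g_a$, the ratio $\mathsf J^{D-3}/\mathsf M^{D-2}$ is a fixed multiple of $a^{D-3}/(1+a^2)$, which increases from $0$ to $\infty$. Hence some rescaled $g_a$ has the same $\mathsf M$ and $\mathsf J$ as $g(s)$, and it is not isometric to $g(s)$. The common ratio tends to infinity with $j$.

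\begin{remark}
The argument does not locate the values $a_j$, and it describes the branches only near the Myers--Perry family. Their continuation towards black rings and other horizon topologies, observed numerically in \cite{DSW,EFM}, remains open.
\end{remark}

\end{document}
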